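\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\n}{\mathfrak{n}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\qed}{\hfill$\Box$\medskip}

\title{Principal subspaces and a vertex operator construction of the BPS Lie algebras of all quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Using the principal subspaces of all levels at once, we extend the Frenkel--Kac
construction from Kac--Moody algebras to the BPS Lie algebras of
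arbitrary quivers, loops allowed. Let $V$ be the lattice vertex
algebra of a quiver and $T$ its translation operator. We find
defining relations for the subalgebra of Borcherds' Lie algebra
$V/TV$ obtained from the vertex operators of the simple roots, and
their normally ordered powers, by taking all singular terms of
operator products. We prove that it is the positive half of a
generalized Kac--Moody algebra, and that it is isomorphic to the BPS Lie
algebra, that is, to the positive half of the Maulik--Okounkov Lie
algebra. We then exhibit generators as the kernel of an explicit
operator, and show that the coefficients of the cuspidal polynomials
cannot decrease when arrows between distinct vertices are added.
\end{abstract}

\section{Introduction}

The construction of Frenkel and Kac \cite{FK} realizes a simple Lie
algebra of type $A$, $D$ or $E$, and the level $1$ modules for its
affinization, by vertex operators attached to the root lattice. Two
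lines of work that grew out of this construction meet in the present
paper, and we recall them in turn.

The first concerns principal subspaces. Feigin and Stoyanovsky
\cite{FS} considered the part of a standard module generated from
the highest weight vector by the currents of the simple roots. They
described its dual as a space of rational functions, and found the sum
sides of the Rogers--Ramanujan and Gordon--Andrews identities among
the graded dimensions. Georgiev \cite{G} constructed quasi-particle
bases in type $A$. Capparelli, Calinescu, Lepowsky and Milas
(\cite{CLM}, \cite{CalLM}) made presentations and exact sequences the
basis of the theory. Sadowski \cite{Sa} proved presentations for all the
standard $\widehat{\mathfrak{sl}(3)}$-modules by working
inside tensor powers of lattice modules; see also \cite{AKS} and
\cite{BK}. For more general lattices, the level $1$ principal subspaces
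were studied by Roitman \cite{R} and by Milas and Penn \cite{MiP}.
Dotsenko and Mozgovoy \cite{DoM} related them to the
Donaldson--Thomas invariants of symmetric quivers without potential.

The second concerns the Lie algebra that should be attached to an
arbitrary quiver. Frenkel \cite{F} and Borcherds \cite{B1} realized
the Kac--Moody algebra of a quiver without loops by vertex operators
of weight $1$. Outside finite type this algebra accounts for only part
of the representation theory of the quiver. Kac \cite{K1} showed that the
absolutely indecomposable representations of dimension $d$ over
$\mathbb{F}_q$ are counted by a polynomial $A_d(q)$. Its constant term
is the Kac--Moody root multiplicity \cite{Ha}, and all its coefficients are
nonnegative \cite{HLR}. Two graded Lie algebras whose root spaces have
the full polynomials $A_d(q)$ as graded dimensions have been built by
geometric means (see the survey \cite{Sc}). One is the BPS Lie algebra
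of Davison and Meinhardt \cite{DaM} for the tripled quiver with
potential, defined by vanishing cycles. The other is the Lie algebra of
Maulik and Okounkov \cite{MO}, defined by stable envelopes. Davison,
Hennecart and Schlegel Mejia \cite{DHS} proved that the first is the
positive half of a generalized Kac--Moody algebra, whose existence had
been predicted by Bozec and Schiffmann \cite{BS}. Botta and Davison
\cite{BD} identified it with the positive half of the second (see also
\cite{SV}).

We show that this Lie algebra is already present in the lattice vertex
algebra. One has only to keep all the singular terms of the operator
products, where the classical construction keeps the simple poles.
The principal subspaces are what allow us to prove this.

We now describe the main result. Let $\Gamma$ be a finite quiver with
vertex set $I$. Let $V$ be the vertex algebra of its root lattice
$\bigoplus_{i\in I}\mathbb{Z}\alpha_i$, with translation operator $T$
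and products $a_{(n)}b$. Put
\begin{equation}\label{gens}
v_{i,1}=e^{\alpha_i},\qquad v_{i,r+1}=(v_{i,r})_{(-1)}e^{\alpha_i}\qquad(i\in I,\ r\ge1).
\end{equation}
If there is no loop at $i$, then $v_{i,r}=0$ for $r>1$. Let $L$ be the
smallest subspace of $V$ that contains the $v_{i,r}$ and is closed under
$T$ and under the products $a_{(n)}b$ with $n\ge0$. Then
\begin{equation}\label{defn}
\n=L/TL,\qquad [a,b]=a_{(0)}b,
\end{equation}
is a Lie algebra, and it embeds in $V/TV$. We prove that $\n$ has a
system of generators whose only relations are those of a generalized
Kac--Moody algebra (Theorem \ref{main}), and that
\[
\n\simeq\mathfrak{g}^{\mathrm{BPS}}_\Gamma
\]
as bigraded Lie algebras (Theorem \ref{bps}). Vectors of conformal
weight $1-j$ correspond to the coefficient of $q^j$ in the Kac polynomial.

The proof has three steps. We first give presentations, and describe the
duals, of the vacuum principal subspaces $W_k\subset V^{\otimes k}$ for
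every $\Gamma$ and $k$. As $k\to\infty$ their graded dimensions tend to
Hua's generating function for the Kac polynomials, and this determines the
size of $\n$. We then show that the union of the duals is closed under a
Poisson bracket, which gives a cobracket on $\n$. Finally, the cobracket
yields a Casimir identity on $H_2(\n)$, and this identity rules out a minimal
unexpected relation. Geometry is used only at the end, when we quote the
structure of $\mathfrak{g}^{\mathrm{BPS}}_\Gamma$ in order to compare it with $\n$.

Several of the ideas come from earlier work. The first step adapts the
filtration of \cite{FS} and the projections of \cite{G}. The relation between
Hua's formula and fermionic forms appears in work of Mozgovoy \cite{M}.
Extracting counting invariants from a vertex Lie algebra modulo
translations is the method of \cite{DoM}. In the setting of that paper the
resulting Lie algebra is in general different from the BPS Lie algebra, which is
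abelian there. Our Poisson bracket is that of monopole spaces \cite{FKMM}, and the
local rings that occur are those of zastava spaces and Coulomb branches
\cite{BFN}. Its compatibility with the vertex operators is a classical analogue of
the compatibility between Hall products and vertex coproducts in
\cite{JKL}. The last step follows the pattern of \cite{GL}, \cite{GK} and
\cite{B3}. The closest recent results are those of Jindal and Negu\c{t}
(\cite{JN1}, \cite{JN2}). They describe equivariant BPS Lie algebras inside
shuffle algebras and express the coefficients of Kac polynomials as
dimensions of spaces of polynomials. The bracket there is the shuffle
commutator. The bracket (\ref{defn}) is a residue of an operator product,
and it involves no equivariant parameters.

In Section 2 we fix notation and recall Hua's formula. In Section 3 we study
the principal subspaces. In Section 4 we construct the cobracket and the
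Casimir operator. In Section 5 we prove the presentation of $\n$. In Section 6
we make the comparison with the BPS Lie algebra and give two applications to
cuspidal polynomials.

\section{Preliminaries}

We work over $\C$. Let $g_i$ be the number of loops at $i\in I$, and for
$i\neq j$ let $m_{ij}$ be the number of arrows joining $i$ and $j$, in either
direction. On $Q=\bigoplus_i\mathbb{Z}\alpha_i$ we have the even form
\[
\ip{\alpha_i}{\alpha_i}=2-2g_i,\qquad \ip{\alpha_i}{\alpha_j}=-m_{ij}\quad(i\ne j).
\]
We call $i$ {\em real} if $g_i=0$. Thus $\ip{\alpha_i}{\alpha_j}\le0$ unless
$i=j$ is real. Let $Q_+=\sum_i\mathbb{Z}_{\ge0}\alpha_i$. The {\em support} of
$d=\sum d_i\alpha_i\in Q_+$ is the full subquiver on $\{i\mid d_i\neq0\}$, and
its {\em height} is $\sum d_i$. We set
\[
\FF=\{d\in Q_+\setminus\{0\}\mid \ip{d}{\alpha_i}\le0\mbox{ for all }i\in I\}.
\]
The inequality here is automatic when $i$ is not real.

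Choose a bimultiplicative map $\epsilon:Q\times Q\to\{\pm1\}$ with
$\epsilon(\alpha,\beta)\epsilon(\beta,\alpha)=(-1)^{\ip{\alpha}{\beta}}$. Let
\[
V=\C[\alpha_i(-m)\mid i\in I,\ m\ge1]\otimes\C_\epsilon[Q]
\]
be the lattice vertex algebra (\cite{B1}, \cite{LL}), with vacuum $\one$ and
vertex operators $Y(a,z)=\sum_n a_{(n)}z^{-n-1}$. We allow the form to be
degenerate, since no conformal vector is needed. The vector $e^d$ has {\em
charge} $d$ and {\em weight} $\frac12\ip{d}{d}$, while $\alpha_i(-m)$ has
charge $0$ and weight $m$. We write $V_d$ for the subspace of charge $d$. For
$\beta_1,\dots,\beta_n\in Q$ with sum $d$,
\begin{multline}\label{product}
Y(e^{\beta_1},z_1)\cdots Y(e^{\beta_n},z_n)\one\\
=\prod_{s<t}\epsilon(\beta_s,\beta_t)(z_s-z_t)^{\ip{\beta_s}{\beta_t}}
\exp\Big(\sum_{s}\sum_{m\ge1}\frac{\beta_s(-m)}{m}z_s^m\Big)e^d.
\end{multline}
Each factor of the product is symmetric in $s$ and $t$ as a rational function.

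Define $L$ and $\n$ by (\ref{gens}) and (\ref{defn}). The {\em degree} of a
homogeneous vector is $1$ minus its weight. Then
\begin{equation}\label{degree}
\deg a_{(n)}b=\deg a+\deg b+n,\qquad \deg v_{i,r}=1+r(g_i-1).
\end{equation}
In particular $\n=\bigoplus\n_{d,j}$ is a Lie algebra graded by the charge
$d\in Q_+\setminus\{0\}$ and the degree $j$. For real $i$, let $e_i\in\n$ be the
class of $e^{\alpha_i}$.

\begin{lemma}\label{basic}
If $\n_{d,j}\ne0$, then $d$ has connected support and
$0\le j\le1-\frac12\ip{d}{d}$. The degree $0$ part of $\n$ is generated by the
$e_i$ with $i$ real.
\end{lemma}
{\em Proof:} By the commutator formula, $\n$ is spanned by the classes of
the vectors $a^1_{(n_1)}\cdots a^{l-1}_{(n_{l-1})}a^l$, where $n_s\ge0$ and
each $a^s$ is one of the nonzero $v_{i,r}$. By (\ref{degree}), such a vector has
degree at least $0$. Equality holds only if all the $n_s$ vanish and each $a^s$
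is $e^{\alpha_i}$ for a real $i$. The upper bound on $j$ holds in all of $V_d$.
If $i\ne i'$ and $m_{ii'}=0$, the fields of $v_{i,r}$ and $v_{i',r'}$ commute.
By induction on $l$, a nonzero vector of the above form therefore has connected
support. \qed

The space $L$ is a vertex Lie algebra (a Lie conformal algebra). Let $U$ be
its universal enveloping vertex algebra. We use the following standard facts
(\cite{P}; see also \cite{DoM}). The algebra $U$ contains $L$. The spans of the
vectors $a^1_{(-1)}\cdots a^l_{(-1)}\one$ with $a^s\in L$ and $l\le n$ form an
exhaustive filtration of $U$, whose associated graded space is the symmetric
algebra $S(L)$. There is a vertex algebra homomorphism $\Delta:U\to U\otimes U$
with $\Delta a=a\otimes\one+\one\otimes a$ for $a\in L$, and $L$ is the space of
all primitive elements. In each charge the weights of $U$ are bounded below,
and the weight spaces are finite-dimensional. We write $U'$ for the graded dual.
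It is a commutative algebra under the transpose of $\Delta$. In graded
dimensions, $y^dq^N$ records charge $d$ and weight $N$.

Let $\lambda=(\lambda^i)_{i\in I}$ be a tuple of partitions, and let
$n_{i,r}$ be the number of parts of $\lambda^i$ equal to $r$. Put
$|\lambda|=\sum_i|\lambda^i|\alpha_i$,
\[
d^{\ell}(\lambda)=\sum_i\sum_{r\ge\ell}n_{i,r}\alpha_i\quad(\ell\ge1),\qquad
H_\lambda(q)=\frac{q^{\frac12\sum_\ell\ip{d^\ell(\lambda)}{d^\ell(\lambda)}}}
{\prod_{i,r}(q)_{n_{i,r}}},
\]
where $(q)_n=(1-q)\cdots(1-q^n)$. Write the Kac polynomials of $\Gamma$ as
$A_d(q)=\sum_ja_{d,j}q^j$. Hua's formula \cite{Hu}, after the substitution
$q\mapsto q^{-1}$ in its rational coefficients, states that
\begin{equation}\label{hua}
\sum_\lambda H_\lambda(q)y^{|\lambda|}
=\prod_{d\neq0}\prod_j\prod_{n\ge1}(1-q^{n-j}y^d)^{-a_{d,j}}.
\end{equation}

\section{Principal subspaces, their duals, and ideals}

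For $k\ge1$, let $\pi_k:U\to V^{\otimes k}$ be the homomorphism that sends
$a\in L$ to the sum of its $k$ copies in the tensor factors. We call
\[
W_k=\pi_k(U)
\]
the {\em principal subspace of level $k$}. If $\Gamma$ has type $A$, $D$ or
$E$, it is the usual principal subspace $W(k\Lambda_0)$.

\begin{lemma}\label{faithful}
On each subspace of $U$ of fixed charge and weight, $\pi_k$ is injective for
all large $k$.
\end{lemma}
{\em Proof:} Projecting the last tensor factor onto charge $0$ shows that
$\mathrm{Ker}\,\pi_{k+1}\subset\mathrm{Ker}\,\pi_k$. Suppose that $a\in U$ has
filtration degree exactly $n\ge1$. The component of $\pi_n(a)$ in which all $n$
factors have nonzero charge is the symmetrization of the symbol of $a$ in
$S^n(L)$. It is nonzero because $L\subset V$. So the kernels have zero
intersection, and the claim follows by finite-dimensionality. \qed

We now introduce the quasi-particles. Define $E_{i,r}\in U$ by Newton's
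recursion
\begin{equation}\label{newton}
E_{i,0}=\one,\qquad rE_{i,r}=\sum_{s=1}^r(-1)^{s-1}(v_{i,s})_{(-1)}E_{i,r-s},
\end{equation}
where the products are taken in $U$. Put $E_i(x)=\sum_rE_{i,r}x^r$. The
recursion can be solved for the $v_{i,r}$, so the $E_{i,r}$ generate $U$. If $i$
is real, then $E_{i,r}=\frac1{r!}(e^{\alpha_i})_{(-1)}^r\one$.

\begin{lemma}\label{grouplike}
We have $\pi_kE_i(x)=(\one+xe^{\alpha_i})^{\otimes k}$ and
$\Delta E_i(x)=E_i(x)\otimes E_i(x)$.
\end{lemma}
{\em Proof:} We compare the coefficients of $x^r$, by induction on $r$. For
$1\le s\le r$, let $B_s$ be the sum over all ways of putting $v_{i,s}$ in one
tensor factor, $e^{\alpha_i}$ in $r-s$ other factors, and $\one$ in the rest.
Let $B_{r+1}=0$. By the inductive hypothesis and (\ref{gens}),
\[
\pi_k\big((v_{i,s})_{(-1)}E_{i,r-s}\big)=B_s+B_{s+1}.
\]
Hence $r\pi_kE_{i,r}=B_1$, which is the first assertion. The second follows from
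$(\pi_k\otimes\pi_k)\Delta=\pi_{2k}$ and Lemma \ref{faithful}. \qed

A {\em configuration} is a finite set $P$ whose elements $p$ have colors
$i_p\in I$. We write $\alpha_p=\alpha_{i_p}$, attach variables $x_p,z_p$ to
$p$, and set
\[
\EE_P=\prod_{p\in P}Y(E_{i_p}(x_p),z_p)\one
\]
for some ordering of $P$. The coefficients of these series span $U$. For
$F\in U'$, locality and the vacuum axiom show that $F(\EE_P)$ is the expansion of
a function
\begin{equation}\label{ring}
F_P\in\C[x_p,\ z_p,\ (z_p-z_{p'})^{-1}\mid p,p'\in P,\ p\neq p'],
\end{equation}
which does not depend on the ordering.

A family $F=(F_P)$ of functions as in (\ref{ring}) is {\em homogeneous} of charge
$d$ and weight $N$ if each $F_P$ is homogeneous of degree $d_i$ in the $x_p$ of
color $i$, for every $i$, and of degree $N-\sum_id_i(1-g_i)$ in the $z_p$. Let
$\OO$ be the span of the homogeneous families that satisfy the following
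conditions.
\begin{itemize}
\item[(a)] The family is compatible with color-preserving bijections, and
$F_P|_{x_p=0}=F_{P\setminus\{p\}}$.
\item[(b)] If $p\ne p'$ and $m=-\ip{\alpha_p}{\alpha_{p'}}\ge0$, then the
coefficient of $x_p^rx_{p'}^s$ in $F_P$ has a pole of order at most
$m\min(r,s)$ along $z_p=z_{p'}$.
\item[(c)] If $p\ne p'$ have the same real color, then $F_P$ is regular along
$z_p=z_{p'}$. Its restriction to this hyperplane is $F_{P\setminus\{p'\}}$ with
$x_p$ replaced by $x_p+x_{p'}$.
\end{itemize}
Exactly one of (b) and (c) applies to each pair $p\neq p'$. The space $\OO$ is an
algebra under $(FG)_P=F_PG_P$. Let $\OO_k$ be the subspace of families having
degree at most $k$ in every $x_p$.

We record a consequence of (a) and (c). Let $p,p'$ have the same real color,
and let $n\ge0$. Replace these two elements by $n$ elements of that color, with
variables $x_1,\dots,x_n$ and $u_1,\dots,u_n$. Let $\phi_n(u_1,\dots,u_n)$ be the
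coefficient of $x_1\cdots x_n$ in the resulting function; we suppress the
variables of the other elements. Then $\phi_n$ is symmetric and has no pole along
$u_s=u_t$. For $r+s=n$,
\begin{equation}\label{split}
\mbox{the coefficient of }x_p^rx_{p'}^s\mbox{ in }F_P\mbox{ is }\
\frac1{r!\,s!}\phi_n(\underbrace{z_p,\dots,z_p}_{r},\underbrace{z_{p'},\dots,z_{p'}}_{s}).
\end{equation}

Given $\lambda=(\lambda^i)$, let $P_\lambda$ have one element $p$ of color $i$
for each part $r_p$ of $\lambda^i$. Let $F_\lambda$ be the coefficient of
$\prod_px_p^{r_p}$ in $F_{P_\lambda}$. By (a), the $F_\lambda$ determine $F$.
Put
\[
\omega_\lambda=\prod_{p<p'}\Big(\epsilon(\alpha_p,\alpha_{p'})
(z_p-z_{p'})^{\ip{\alpha_p}{\alpha_{p'}}}\Big)^{\min(r_p,r_{p'})}.
\]
Let $R_\lambda$ be the ring of polynomials in the $z_p$ that are invariant under
the permutations preserving $i_p$ and $r_p$. We fix an order on $I$, and order the
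$\lambda$ with a given $|\lambda|$ by comparing lexicographically the first
components in which they differ.

\begin{lemma}\label{leading}
If $F\in\OO$ has charge $|\lambda|$ and $F_\mu=0$ for all $\mu>\lambda$, then
$F_\lambda\in\omega_\lambda R_\lambda$.
\end{lemma}
{\em Proof:} The symmetry follows from (a), and the poles are controlled by (b).
It remains to consider $p,p'$ of the same real color, with $r=r_p\ge s=r_{p'}$. We
must show that $F_\lambda$ vanishes to order $2s$ along $z_p=z_{p'}$.

Let $\phi$ be the coefficient of $\prod_{p''\ne p,p'}x_{p''}^{r_{p''}}$ in
$\phi_{r+s}$, and let
\[
\psi=\phi(z,\dots,z,u_1,\dots,u_s).
\]
The restriction of $\psi$ to $u_1=z$ is a multiple of $F_\mu$, where $\mu$ is
obtained from $\lambda$ by replacing the parts $r,s$ with $r+1,1,\dots,1$. Since
$\mu>\lambda$, this restriction vanishes. By the symmetry of $\phi$, the
restriction of $\partial\psi/\partial u_1$ to $u_1=z$ is $\frac1{r+1}$ times the
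$z$-derivative of $\psi|_{u_1=z}$, so it vanishes as well. Thus $\psi$ is divisible
by $\prod_t(u_t-z)^2$. Now set $z=z_p$ and $u_1=\dots=u_s=z_{p'}$, and use
(\ref{split}). \qed

\begin{theorem}\label{principal}
The map $F\mapsto(F_P)$ is an isomorphism of graded algebras $U'\to\OO$, and it
identifies $W_k'$ with $\OO_k$. The kernel of $\pi_k$ is the ideal of the vertex
algebra $U$ generated by the $E_{i,r}$ with $r>k$. The graded dimension of $W_k$ is
\[
\sum_{\lambda:\ \mathrm{all\ parts}\ \le k}H_\lambda(q)y^{|\lambda|},
\]
and that of $U$ is the sum over all $\lambda$.
\end{theorem}
{\em Proof:} The map is injective because the coefficients of the $\EE_P$ span
$U$. It is multiplicative because $\Delta\EE_P=\EE_P\otimes\EE_P$. By Lemma
\ref{faithful}, $U'$ is the union of the $W_k'$. By Lemma \ref{grouplike},
\begin{equation}\label{layers}
\pi_k\EE_P=\sum_{S_1,\dots,S_k\subset P}\ \bigotimes_{\ell=1}^k\
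\prod_{p\in S_\ell}x_pY(e^{\alpha_p},z_p)\one.
\end{equation}
In the coefficient of $x_p^rx_{p'}^s$, at most $\min(r,s)$ of the sets $S_\ell$
contain both $p$ and $p'$. So (\ref{product}) gives (b). If $p$ and $p'$ have the
same real color, a factor containing both vanishes along $z_p=z_{p'}$, and this
gives (c). Condition (a) is clear. Hence $W_k'\subset\OO_k$.

Now let all the parts of $\lambda$ be at most $k$. Consider
$F=(\varphi_1\otimes\dots\otimes\varphi_k)\circ\pi_k$, where $\varphi_\ell$ lies
in the graded dual of $V_{d^\ell(\lambda)}$. A term of (\ref{layers}) that
contributes to $F_\mu$ gives, for each $i$, a $0$--$1$ matrix with row sums
$\mu^i$ whose column sums form the conjugate of $\lambda^i$. This forces
$\mu^i\le\lambda^i$ in the dominance order for every $i$. Thus $F_\mu=0$ for
$\mu>\lambda$. For $\mu=\lambda$ the only possibility is
$S_\ell=\{p\mid r_p\ge\ell\}$. By (\ref{product}),
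\[
F_\lambda=\omega_\lambda f_1\cdots f_k,
\]
where $f_\ell$ can be any polynomial in the power sums
$\sum_{p:\,i_p=i,\ r_p\ge\ell}z_p^m$, for $i\in I$ and $m\ge1$. The differences of
these power sums for consecutive $\ell$ generate $R_\lambda$. So the products
$f_1\cdots f_k$ span $R_\lambda$.

Given a homogeneous $G\in\OO_k$, let $\lambda$ be largest with $G_\lambda\neq0$.
Its parts are at most $k$. By Lemma \ref{leading} and the last paragraph, we can
subtract an element of $W_k'$ from $G$ so as to lower $\lambda$. Therefore
$W_k'=\OO_k$ and $U'=\OO$. We have also shown that $\OO_k$ has a filtration with
quotients $\omega_\lambda R_\lambda$. The function $\omega_\lambda$ corresponds to
the weight
\[
\frac12\sum_{p,p'}\ip{\alpha_p}{\alpha_{p'}}\min(r_p,r_{p'})
=\frac12\sum_\ell\ip{d^\ell(\lambda)}{d^\ell(\lambda)},
\]
so this quotient has graded dimension $H_\lambda(q)y^{|\lambda|}$.

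Finally, the ideal in the statement lies in $\mathrm{Ker}\,\pi_k$ by Lemma
\ref{grouplike}. A functional vanishing on this ideal belongs to $\OO_k=W_k'$, and
so it vanishes on $\mathrm{Ker}\,\pi_k$. \qed

For $i\in I$ and $m\ge0$, the operator $\sum_{p:\,i_p=i}z_p^mx_p\partial_{x_p}$
preserves (a)--(c), and so defines a derivation of $\OO$. Let $h_{i,m}$ be the
transposed operator on $U$. It is a coderivation that kills $\one$, so it
preserves the space $L$ of primitive elements. Define $h_{i,m}$ on $V_d$ by
\[
h_{i,0}=d_i,\qquad h_{i,m}=m\frac{\partial}{\partial\alpha_i(-m)}\quad(m\ge1).
\]
By (\ref{product}), $\pi_1$ intertwines the two definitions. Hence the subspace
$L\subset V$ is stable under the $h_{i,m}$, and therefore under the Heisenberg
operators
\begin{equation}\label{heis}
\alpha_i(m)=\sum_j\ip{\alpha_i}{\alpha_j}h_{j,m}\qquad(m\ge0).
\end{equation}

\begin{corollary}\label{kac}
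The natural map $\n\to V/TV$ is injective, and $\dim\n_{d,j}=a_{d,j}$.
\end{corollary}
{\em Proof:} Choose $i$ with $d_i\ne0$. On $V_d$ the operator $h_{i,1}$ is locally
nilpotent and $[h_{i,1},T]=d_i$. As for any such module over the Weyl algebra,
$V_d=\C[T]\otimes\mathrm{Ker}\,h_{i,1}$, and the same holds for the submodule
$L_d$. Thus $L\cap TV=TL$, and $L$ is a free $\C[T]$-module. The graded dimension
of $U$, which equals that of $S(L)$, is therefore
\[
\prod_{d,j}\prod_{n\ge1}(1-q^{n-j}y^d)^{-\dim\n_{d,j}}.
\]
Compare this with Theorem \ref{principal} and (\ref{hua}). \qed

\begin{remark}\em
In types $A$, $D$ and $E$, Theorem \ref{principal} recovers the known presentation
and graded dimension of $W(k\Lambda_0)$. The limit $k\to\infty$ is essential for
Corollary \ref{kac}. Although $\n$ is defined at level $1$, the space $W_1$ is in
general not an enveloping algebra. We do not consider non-vacuum highest weights
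in this paper. \em
\end{remark}

\section{A cobracket and a Casimir operator}

For each configuration $P$, define a skew-symmetric biderivation of the ring
(\ref{ring}) by
\begin{equation}\label{poisson}
\{F,G\}=\sum_px_p\big(F_{z_p}G_{x_p}-F_{x_p}G_{z_p}\big)
+\sum_{p\ne p'}\frac{\ip{\alpha_p}{\alpha_{p'}}}{z_p-z_{p'}}\,
x_px_{p'}F_{x_p}G_{x_{p'}}.
\end{equation}
Here a variable written as a subscript denotes a partial derivative, and the
second sum runs over ordered pairs.

\begin{lemma}\label{closed}
If $F,G\in\OO$, then the family $(\{F_P,G_P\})$ belongs to $\OO$.
\end{lemma}
{\em Proof:} The bracket adds charges, and it adds weights and subtracts $1$.
Every term of (\ref{poisson}) that involves $p$ is divisible by $x_p$, which gives
(a). For the other conditions, fix $p\ne p'$ and call their variables $x,z$ and
$x',z'$. We drop $P$ from the notation.

Suppose that $m=-\ip{\alpha_p}{\alpha_{p'}}\ge0$. The functions satisfying (b) for
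this pair form the subring generated by
\[
\xi=xx'(z-z')^{-m},
\]
by all the variables, and by the inverses of the differences other than
$\pm(z-z')$. It suffices to check that brackets of these generators lie in the
subring. We have
\[
\{x,\xi\}=-x\xi_z-\frac{m\,xx'}{z-z'}\xi_{x'}
=\frac{mx\xi}{z-z'}-\frac{mx\xi}{z-z'}=0,
\]
and in the same way $\{x',\xi\}=0$. Also $\{z,\xi\}=\{z',\xi\}=\xi$ and
$\{x,x'\}=-m(z-z')^{m-1}\xi$, which is zero if $m=0$. For a third element $p''$,
\[
\{x_{p''},\xi\}=\Big(\frac{\ip{\alpha_{p''}}{\alpha_p}}{z_{p''}-z}
+\frac{\ip{\alpha_{p''}}{\alpha_{p'}}}{z_{p''}-z'}\Big)x_{p''}\xi.
\]
The remaining brackets visibly lie in the subring. This proves (b).

Now suppose that $p$ and $p'$ have the same real color. Put $X=x+x'$. Let $f(X,Z)$
and $g(X,Z)$ be the restrictions of $F$ and $G$ to $z=z'=Z$. By (\ref{split}) and
the symmetry of $\phi_n$, on this hyperplane we have
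\[
F_z=\frac xXf_Z,\qquad F_{z'}=\frac{x'}Xf_Z,\qquad F_x=F_{x'}=f_X.
\]
Thus $F=f(X,z')+(z-z')\frac xXf_Z(X,z')$ modulo $(z-z')^2$, and
\[
F_x-F_{x'}\equiv(z-z')f_Z/X\pmod{(z-z')^2}.
\]
The same formulas hold for $G$. The terms of the second sum in (\ref{poisson})
indexed by $(p,p')$ and $(p',p)$ add up to
\[
\frac{2xx'}{z-z'}\big((F_x-F_{x'})G_{x'}-F_{x'}(G_x-G_{x'})\big).
\]
This is regular along the hyperplane, where it equals
$\frac{2xx'}X(f_Zg_X-f_Xg_Z)$. The terms of the first sum indexed by $p$ and $p'$
restrict to $\frac{x^2+x'^2}X(f_Zg_X-f_Xg_Z)$. The total is $X(f_Zg_X-f_Xg_Z)$,
which is the term of $\{f,g\}$ belonging to the merged element. The other terms
restrict correctly because $xF_x+x'F_{x'}$ restricts to $Xf_X$, and similarly for
$G$. This proves (c). \qed

Let $\delta:U\to U\otimes U$ be the transpose of the bracket on $\OO=U'$. Let
$\mathfrak{m}\subset\OO$ be the ideal spanned by the elements of nonzero charge.
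Then $L$ is the annihilator of $\C+\mathfrak{m}^2$. Since
$\{\OO,\OO\}\subset\mathfrak{m}$, we have
$\{\C+\mathfrak{m}^2,\OO\}\subset\mathfrak{m}^2$, and so
$\delta L\subset L\otimes L$. The bracket (\ref{poisson}) is invariant under
simultaneous translation of the $z_p$, so $\delta T=(T\otimes1+1\otimes T)\delta$.
We obtain a map
\[
\delta:\n\longrightarrow\Lambda^2\n,
\]
where $a\wedge b=a\otimes b-b\otimes a$. It preserves the total charge and the
total degree. We write $a\cdot$ for the adjoint action of $a\in\n$ on
$\Lambda^2\n$.

\begin{lemma}\label{cocycle}
If $a,b\in\n$ have charges $\alpha,\beta$, then
\begin{equation}\label{coc}
\delta[a,b]=a\cdot\delta b-b\cdot\delta a+\ip{\alpha}{\beta}\,a\wedge b.
\end{equation}
\end{lemma}
{\em Proof:} Write $(z+u-w)^{-1}=\sum_{m,n\ge0}c_{mn}u^mw^nz^{-m-n-1}$, so that
$c_{00}=1$. We claim that for all $a,b\in U$ the following holds in the vertex
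algebra $U\otimes U$:
\begin{align}
\delta\big(Y(a,z)b\big)={}&Y(\delta a,z)\Delta b+Y(\Delta a,z)\delta b\nonumber\\
&+\sum_{i,j,m,n}\frac{\ip{\alpha_i}{\alpha_j}c_{mn}}{z^{m+n+1}}
\Big(Y\big((h_{i,m}\otimes1)\Delta a,z\big)(1\otimes h_{j,n})\Delta b\label{master}\\
&\hspace{1.35in}-Y\big((1\otimes h_{i,m})\Delta a,z\big)(h_{j,n}\otimes1)\Delta b\Big).\nonumber
\end{align}
The sum is finite, since $h_{i,m}$ preserves charge and lowers weight by $m$.

It is enough to take $a=\EE_{P'}$ and $b=\EE_{P''}$. Call the position variables
$u_p$ for $p\in P'$ and $w_p$ for $p\in P''$. Let $P=P'\sqcup P''$. By
associativity, $F(Y(a,z)b)$ is the expansion of $F_P$ at $z_p=z+u_p$ for
$p\in P'$ and $z_p=w_p$ for $p\in P''$. The mixed differences are expanded in
nonnegative powers of the $u_p$ and $w_p$. Pair (\ref{master}) with $F\otimes G$.
The left side gives $\{F_P,G_P\}$. Since $\Delta a=a\otimes a$ and
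$\Delta b=b\otimes b$, the first two terms on the right give the terms of
(\ref{poisson}) with all indices in $P'$, and with all indices in $P''$,
respectively. The last sum gives the terms with one index in each. This proves the
claim.

Now let $a,b\in L$. Take the residue of (\ref{master}) in $z$, modulo
$TL\otimes L+L\otimes TL$. The left side gives $\delta[a,b]$, and
$Y(\Delta a,z)\delta b$ gives $a\cdot\delta b$. If $\delta a=\sum a'\otimes a''$
with $a',a''\in L$, then
\[
Y(\delta a,z)\Delta b=\sum\big(Y(a',z)b\otimes e^{zT}a''+e^{zT}a'\otimes Y(a'',z)b\big).
\]
This gives $\sum([a',b]\otimes a''+a'\otimes[a'',b])=-b\cdot\delta a$. Since
$h_{i,m}\one=0$, the expression in large parentheses in (\ref{master}) is
\[
e^{zT}h_{i,m}a\otimes h_{j,n}b-h_{j,n}b\otimes e^{zT}h_{i,m}a.
\]
Here $h_{i,m}a$ and $h_{j,n}b$ lie in $L$. So only the terms with $m=n=0$
contribute, and they give $\ip{\alpha}{\beta}a\wedge b$. \qed

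Define the {\em Casimir operator} $D:\n\to[\n,\n]$ to be the composition of
$\delta$ with $a\wedge b\mapsto[a,b]$. Define $\rho:\n\to\n$ by
\[
\rho=\tfrac12\ip{d}{d}-D\quad\mbox{on }\n_d.
\]

\begin{lemma}\label{casimir}
The operator $\rho$ is a derivation of $\n$. It acts as the scalar
$\frac12\ip{d}{d}$ on the charge $d$ parts of both $H_1(\n)=\n/[\n,\n]$ and
$H_2(\n)$.
\end{lemma}
{\em Proof:} Applying the bracket to (\ref{coc}) gives
\[
D[a,b]=[Da,b]+[a,Db]+\ip{\alpha}{\beta}[a,b],
\]
so $\rho$ is a derivation. The assertion about $H_1$ holds because
$D\n\subset[\n,\n]$.

The boundaries in $\Lambda^2\n$ are spanned by the elements
$[a,b]\wedge c+[b,c]\wedge a+[c,a]\wedge b$. Modulo boundaries, therefore,
$a\cdot(b\wedge c)\equiv a\wedge[b,c]$, and so $a\cdot\delta b\equiv a\wedge Db$.
Let $\sigma=\sum_ta_t\wedge b_t$ be a cycle of charge $d$, where $a_t$ and $b_t$
have charges $\beta_t$ and $d-\beta_t$. Apply $\delta$ to $\sum_t[a_t,b_t]=0$ and
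use (\ref{coc}). We obtain
\[
\sum_t\big(a_t\wedge Db_t+Da_t\wedge b_t+\ip{\beta_t}{d-\beta_t}a_t\wedge b_t\big)\equiv0.
\]
The left side is $\frac12\ip{d}{d}\sigma-\rho\sigma$. \qed

\section{Proof of the main result}

We can now give the presentation of $\n$.

\begin{theorem}\label{main}
For every finite quiver $\Gamma$ there is a bigraded complement $\cc$ to $[\n,\n]$
in $\n$ with the following properties. Its degree $0$ part is spanned by the $e_i$
with $i$ real. All the charges of its positive degree part lie in $\FF$. The Lie
algebra $\n$ is the quotient of the free Lie algebra on $\cc$ by the relations
\begin{align}
(\mathrm{ad}\,e_i)^{1-\ip{\alpha_i}{\gamma}}c&=0
&&(i\mbox{ real},\ c\in\cc_\gamma,\ \gamma\ne\alpha_i),\label{R1}\\
[c,c']&=0&&(c\in\cc_\gamma,\ c'\in\cc_{\gamma'},\ \ip{\gamma}{\gamma'}=0).\label{R2}
\end{align}
Thus $\n$ is the positive half of a generalized Kac--Moody algebra.
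\end{theorem}

{\em Proof:} We regard $\n$ as a subalgebra of $V/TV$, by Corollary \ref{kac}.

{\em The degree $0$ part.} For real $i$, let $f_i\in V/TV$ be the multiple of the
class of $e^{-\alpha_i}$ for which $[e_i,f_i]$ is the class of $\alpha_i(-1)\one$.
These elements satisfy the Chevalley and Serre relations \cite{B1}. By the
Gabber--Kac theorem \cite{GK}, they define a homomorphism to $V/TV$ from the
derived Kac--Moody algebra $\mathfrak{k}$ of the real vertices. Its kernel is a
graded ideal that meets the Cartan subalgebra trivially, so it is zero. By Lemma
\ref{basic}, the degree $0$ part of $\n$ is the positive half of $\mathfrak{k}$.
It is therefore presented by the Serre relations.

{\em The generators.} Let $\uu$ be the positive degree part of $\n$. We claim that
$\uu$ is a $\mathfrak{k}$-submodule of $V/TV$. Fix a real $i$. Let $B$ be the span
of $L$, $\one$, and the vectors $T^n\alpha_i(-1)\one$. By (\ref{heis}) and
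skew-symmetry, $B$ is closed under $T$ and under the products with $n\ge0$. The
operator $(e^{-\alpha_i})_{(0)}$ commutes with $T$ and is a derivation of all the
products. It sends $e^{\alpha_i}$ into $B$. For $j\neq i$ it kills $e^{\alpha_j}$,
and hence every $v_{j,r}$. It therefore maps $L$ into $B$. The charge $\alpha_i$
does not occur in $\uu$, and the elements of $B$ of nonzero charge lie in $L$.
Since $f_i$ preserves the degree, $[f_i,\uu]\subset\uu$, as claimed.

Each $e_i$ acts locally nilpotently on $\uu$, by the upper bound in Lemma
\ref{basic}. Each vector of $\uu$ is killed by all sufficiently long products of
the $f_i$, because the charges lie in $Q_+$. A $\mathfrak{k}$-module with these two
properties is a direct sum of irreducible lowest weight modules
(\cite{K2}, Theorem 10.7). Hence $\uu$ is the sum of $\sum_i[e_i,\uu]$ and the
space of vectors killed by all the $f_i$. We may thus choose a bigraded complement
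$\cc^+$ to $[\n,\n]\cap\uu$ in $\uu$ that is killed by all the $f_i$. Put
\[
\cc=\cc^+\oplus\bigoplus_{i\ \mathrm{real}}\C e_i.
\]
This is a complement to $[\n,\n]$. It generates $\n$, by induction on the height.
By $\mathfrak{sl}(2)$-theory, the charges of $\cc^+$ lie in $\FF$ and (\ref{R1})
holds.

{\em Orthogonal charges.} Let $\gamma,\gamma'\in\FF$ satisfy
$\ip{\gamma}{\gamma'}=0$, and suppose that $\gamma+\gamma'$ has connected support
$S$. We claim that
\begin{equation}\label{orth}
\gamma\mbox{ and }\gamma'\mbox{ both have support }S,\quad
\ip{\gamma}{\alpha_i}=\ip{\gamma'}{\alpha_i}=0\mbox{ for all }i\in S.
\end{equation}
Indeed, $\ip{\gamma}{\alpha_i}=0$ for every $i$ in the support of $\gamma'$. So no
vertex of $S$ outside the support of $\gamma$ is adjacent to that support. As $S$
is connected, $\gamma$ has support $S$. The claim follows by symmetry.

We can now check (\ref{R2}). If $c$ or $c'$ has degree $0$, it is a case of
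(\ref{R1}). Otherwise $[c,c']$ has degree at least $2$. Either the support of
$\gamma+\gamma'$ is disconnected, or $\ip{\gamma+\gamma'}{\gamma+\gamma'}=0$ by
(\ref{orth}). In both cases $[c,c']=0$ by Lemma \ref{basic}.

{\em A minimal counterexample.} Let $\widetilde\n$ be the Lie algebra generated by
$\cc$ subject to (\ref{R1}) and (\ref{R2}). Let $K$ be the kernel of the surjection
$\widetilde\n\to\n$. We have seen that $K$ vanishes in degree $0$. Suppose that
$K\ne0$, and choose $K_{d,j}\ne0$ with $d$ of least height. Then $j>0$.

We first show that $d\in\FF$. The inner products of the charges of a homogeneous
basis of $\cc$ form a Borcherds--Cartan matrix, and $\widetilde\n$ is the positive
half of the corresponding generalized Kac--Moody algebra (\cite{B2}, \cite{Ju}).
Give the negative generators the opposite charges and degrees. That algebra is
integrable for the $\mathfrak{sl}(2)$ of each real $i$, and its degree $j$ part
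lies in $\widetilde\n$. Hence $\dim\widetilde\n_{d,j}$ is unchanged when $d$ is
replaced by $d-\ip{d}{\alpha_i}\alpha_i$. So is $\dim\n_{d,j}$, because $\uu$ is
integrable. The same therefore holds for $\dim K_{d,j}$. By the minimality of the
height, $\ip{d}{\alpha_i}\le0$ for all real $i$, and so $d\in\FF$.

By minimality again, $[\widetilde\n,K]$ vanishes in charge $d$. In the exact
sequence
\[
H_2(\n)\longrightarrow K/[\widetilde\n,K]\longrightarrow
H_1(\widetilde\n)\longrightarrow H_1(\n)
\]
the last map is an isomorphism, both terms being $\cc$. Hence $H_2(\n)_d\ne0$. By
Lemma \ref{casimir}, $\frac12\ip{d}{d}$ is an eigenvalue of $\rho$ on
$(\Lambda^2\n)_d$.

The lower central series gives a finite $\rho$-stable filtration of
$(\Lambda^2\n)_d$. Its quotients are subquotients of sums of tensor powers
$H_1(\n)^{\otimes r}$ with $r\ge2$. Lemma \ref{casimir} gives the eigenvalues of
$\rho$ on these. So there are charges $\gamma_1,\dots,\gamma_r$ of $\cc$, with
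$r\ge2$ and with sum $d$, such that $\sum_t\ip{\gamma_t}{\gamma_t}=\ip{d}{d}$.
That is,
\begin{equation}\label{zero}
\sum_{t=1}^r\ip{\gamma_t}{d-\gamma_t}=0.
\end{equation}
If $\gamma_t=\alpha_i$ with $i$ real, the corresponding term is
$\ip{\alpha_i}{d}-2<0$. If $\gamma_t\in\FF$, the term is a sum of the nonpositive
numbers $\ip{\gamma_t}{\gamma_s}$ with $s\ne t$. Hence all the $\gamma_t$ lie in
$\FF$, and they are pairwise orthogonal.

Each $\gamma_t$ has connected support by Lemma \ref{basic}. So does $d$, because
$\widetilde\n_d\ne0$ and, by (\ref{R2}), generators with disjoint and nonadjacent
supports commute. Apply (\ref{orth}) to the pairs $\gamma_s,\gamma_t$ whose supports
meet or are adjacent. We find that all the $\gamma_t$ have the same support $S$,
and that $\ip{d}{\alpha_i}=0$ for all $i\in S$.

Let $\gamma$ be any charge of $\cc^+$ with support in $S$. Then
$\ip{\gamma}{d}=0$. Since $\gamma\in\FF$ and $d$ has support $S$, this gives
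$\ip{\gamma}{\alpha_i}=0$ for all $i\in S$. By (\ref{R2}), $\cc_\gamma$ commutes in
$\widetilde\n$ with every generator whose support lies in $S$. A bracket of two or
more generators, of total charge $d$ and degree $j>0$, involves such a $\gamma$, and
so it vanishes. Thus $\widetilde\n_{d,j}=\cc_{d,j}$. This space maps injectively to
$\n$, so $K_{d,j}=0$. This is a contradiction, and the proof is complete. \qed

\begin{remark}\em
In types $A$, $D$ and $E$, Lemma \ref{basic} shows that $\n$ lies in degree $0$, and
we recover the classical construction. If $\Gamma$ is of affine type, with minimal
imaginary root $\theta$, then $\uu$ is spanned by the classes of the $e^{n\theta}$
with $n\ge1$. These central elements are familiar from the toroidal algebras of
\cite{MRY}. If two real vertices are joined by $m$ arrows, then the vectors
$(e^{\alpha_1})_{(j)}e^{\alpha_2}$ with $0\le j<m$ give a basis of
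$\n_{\alpha_1+\alpha_2}$. This matches
$A_{\alpha_1+\alpha_2}(q)=1+q+\dots+q^{m-1}$. The vector with $j=0$ is
$[e_1,e_2]$, and each of the others is an imaginary simple root vector. \em
\end{remark}

\section{The BPS Lie algebra and cuspidal polynomials}

Let $\mathfrak{g}^{\mathrm{BPS}}_\Gamma$ be the BPS Lie algebra of the preprojective
algebra of $\Gamma$, with complex coefficients and the sign conventions of
\cite{DHS}. Equivalently, it is the BPS Lie algebra of the tripled quiver with its
canonical potential. It is graded by $Q_+\setminus\{0\}$ and by cohomological
degree. We use three known results.
\begin{enumerate}
\item The Lie algebra $\mathfrak{g}^{\mathrm{BPS}}_\Gamma$ lies in even
cohomological degrees, and its part of charge $d$ and cohomological degree $-2j$
has dimension $a_{d,j}$. It is the positive half of a generalized Kac--Moody
algebra for the form $\ip{\cdot}{\cdot}$, so it has a bigraded space of generators
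with defining relations (\ref{R1}) and (\ref{R2}) (see \cite{DHS}).
\item The positive half of the Maulik--Okounkov Lie algebra of $\Gamma$ is obtained
from the BPS Lie algebra by extension of scalars to the ring of equivariant
parameters \cite{BD}.
\item If a Lie algebra with such a presentation has graded root multiplicities
$A_d(q)$, then its generators of charge $d$ are counted by the absolutely cuspidal
polynomial $C^{\mathrm{abs}}_{\Gamma,d}(q)$ \cite{BS}.
\end{enumerate}

\begin{theorem}\label{bps}
For every finite quiver $\Gamma$ there is an isomorphism of Lie algebras
\[
\mathfrak{g}^{\mathrm{BPS}}_\Gamma\simeq\n\subset V/TV.
\]
It preserves the charge, and takes cohomological degree $-2j$ to conformal weight
$1-j$. After extension of scalars, $\n$ is isomorphic to the positive half of the
Maulik--Okounkov Lie algebra of $\Gamma$.
\end{theorem}
{\em Proof:} By Theorem \ref{main}, Corollary \ref{kac} and the first result above,
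the two Lie algebras have presentations of the same form and the same bigraded
dimensions. In a Lie algebra with such a presentation, the span of the brackets of
charge $d$ depends only on the generators of smaller height. By induction on the
height, the two spaces of generators have the same bigraded dimensions. Any
bigraded linear isomorphism between them extends to an isomorphism of Lie algebras.
The last assertion follows from the second result above. \qed

By Theorem \ref{main} and the third result above,
\begin{equation}\label{cusp}
C^{\mathrm{abs}}_{\Gamma,d}(q)=\sum_j\dim\big(\n/[\n,\n]\big)_{d,j}\,q^j.
\end{equation}
The Casimir operator singles out representatives for this quotient.

\begin{corollary}
For $d\in\FF$ we have $\n_d=\mathrm{Ker}(D|_{\n_d})\oplus[\n,\n]_d$. Hence $\n$ is
minimally generated by the $e_i$ with $i$ real and the spaces
$\mathrm{Ker}(D|_{\n_d})$ with $d\in\FF$. The graded dimension of
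$\mathrm{Ker}(D|_{\n_d})$ is $C^{\mathrm{abs}}_{\Gamma,d}(q)$.
\end{corollary}
{\em Proof:} Since $D\n_d\subset[\n,\n]_d$, it suffices to show that $D$ is
invertible on $[\n,\n]_d$. Consider a bracket of $r\ge2$ generators, of charges
$\gamma_1,\dots,\gamma_r$ with sum $d$. By Lemma \ref{casimir}, modulo longer
brackets $D$ multiplies it by $\frac12\sum_t\ip{\gamma_t}{d-\gamma_t}$. As after
(\ref{zero}), this number is negative unless the $\gamma_t$ are pairwise
orthogonal. In that case the bracket vanishes by (\ref{R2}). \qed

The construction also allows us to compare different quivers.

\begin{corollary}
Let $\widetilde\Gamma$ be obtained from $\Gamma$ by adding arrows between distinct
vertices. Then there is a surjection of bigraded Lie algebras
$\mathfrak{g}^{\mathrm{BPS}}_{\widetilde\Gamma}\to\mathfrak{g}^{\mathrm{BPS}}_\Gamma$.
For every $d$, the polynomial
$C^{\mathrm{abs}}_{\widetilde\Gamma,d}(q)-C^{\mathrm{abs}}_{\Gamma,d}(q)$ has
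nonnegative coefficients.
\end{corollary}
{\em Proof:} Adding these arrows weakens condition (b). It does not change (a), (c)
or the gradings. So $\OO_\Gamma\subset\OO_{\widetilde\Gamma}$. By Theorem
\ref{principal}, the transpose is a graded surjection
$U_{\widetilde\Gamma}\to U_\Gamma$ that sends each $\EE_P$ to $\EE_P$. It preserves
the vacuum and intertwines the generating fields $Y(E_{i,r},z)$, so it is a
homomorphism of vertex algebras. By (\ref{newton}) it sends $v_{i,r}$ to $v_{i,r}$.
It therefore maps $L_{\widetilde\Gamma}$ onto $L_\Gamma$, and induces a surjection
$\n_{\widetilde\Gamma}\to\n_\Gamma$. Now apply Theorem \ref{bps} and (\ref{cusp}).
\qed

\begin{remark}\em
Corollary \ref{kac}, the first step of the proof of Theorem \ref{main}, and
(\ref{cusp}) do not depend on \cite{DHS} or \cite{BD}. They give vertex-algebraic
proofs of three known theorems: Kac's positivity conjecture \cite{HLR}, his constant
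term conjecture \cite{Ha}, and the positivity conjecture of Bozec and Schiffmann
\cite{DHS}. \em
\end{remark}

\begin{remark}\em
The isomorphism of Theorem \ref{bps} depends on a choice of generators. By work of
Joyce \cite{Jo}, $V$ is the homology of the moduli stack of complexes of
representations of $\Gamma$. It is natural to ask whether the isomorphism can be
induced by a map to this stack. We have not proved this. \em
\end{remark}

\end{document}
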